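\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}
\allowdisplaybreaks[1]
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{\Large\textbf{Naked singularities of a smooth self-gravitating\\ Yang--Mills field}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the spherically symmetric, purely magnetic $SU(2)$ Einstein--Yang--Mills equations in $3+1$ dimensions. Numerical work going back to 1996 indicates that naked singularities occur at the threshold of collapse. We prove that they do. Among smooth characteristic data of small spatial extent, the dispersive ones form an open set, and every boundary point of this set develops a curvature singularity with incomplete future null infinity. The same is true for gravity coupled to three source-free Maxwell fields.
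\end{abstract}

\section{Introduction}

Consider a four-dimensional spacetime with metric $\mathbf g$ and an $SU(2)$ connection $\mathbf A$, written as an $\mathbb R^3$-valued one-form, which solve the Einstein--Yang--Mills equations
\begin{equation}\label{eq:EYM}
\begin{split}
&\mathrm{Ric}_{\alpha\beta}=2\,\mathbf F_{\alpha\gamma}\cdot\mathbf F_\beta{}^{\gamma}-\tfrac12\,\mathbf g_{\alpha\beta}\,\mathbf F_{\gamma\delta}\cdot\mathbf F^{\gamma\delta},\\
&\nabla^\alpha\mathbf F_{\alpha\beta}-e\,\mathbf A^\alpha\times\mathbf F_{\alpha\beta}=0.
\end{split}
\end{equation}
Here $\mathbf F_{\alpha\beta}=\partial_\alpha\mathbf A_\beta-\partial_\beta\mathbf A_\alpha-e\,\mathbf A_\alpha\times\mathbf A_\beta$, and $e\ge0$ is the coupling constant. For $e=0$ the matter consists of three Maxwell fields.

On Minkowski space, smooth Yang--Mills fields stay smooth for all time \cite{EM}. With gravity they can form trapped surfaces \cite{AMY1,AMY2}. Local existence and extension principles in spherical symmetry were obtained in \cite{LW1,LW2}. Following Choptuik's discovery of critical collapse for the scalar field \cite{Cho}, Choptuik, Chmaj and Bizo\'n \cite{CCB} studied numerically the transition from dispersion to collapse for \eqref{eq:EYM}. They found two kinds of threshold solutions. Those of type I approach the static soliton of \cite{BM}. Those of type II concentrate at the centre and appear to form a \emph{naked singularity}, that is, one which is not hidden in a black hole (see also \cite{Gun}). To our knowledge, it has remained open whether \eqref{eq:EYM} forms naked singularities at all.

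For related field equations, smoothness of the data has been the main obstacle. The naked singularities of Christodoulou for the scalar field \cite{Chr94}, and those of Rodnianski and Shlapentokh-Rothman in vacuum \cite{RSR,SR}, arise from data of limited regularity. Charged examples are constructed in \cite{Zhe}. For the scalar field, a neighbourhood of the past light cone of Choptuik's singularity was constructed with computer assistance in \cite{RT}, and discretely self-similar exterior regions in \cite{CK}. The existence of smooth threshold data with naked singularities is stated as a conjecture in \cite{Cic}; see \cite{2plus1} for critical collapse in $2+1$ dimensions. Examples with smooth data are known for dust \cite{Chr84} and perfect fluids \cite{GHJ}, which become singular already in Newtonian gravity.

In this paper we show that \eqref{eq:EYM} forms naked singularities from $C^\infty$ data which are flat near the centre and Schwarzschild outside a ball. If the ball is small compared with $1/e$, then \emph{every} path from a dispersive to a non-dispersive datum in our class contains such an example. No self-similar profile is constructed or assumed.

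\section{Transformation into a transport equation}

As in Christodoulou's treatment of the scalar field \cite{Chr86}, we use a retarded time $u\ge0$ and the area radius $r\ge0$ as coordinates. With $n\in S^2\subset\mathbb R^3$, the purely magnetic ansatz is
\[
\mathbf g=-gh\,du^2-2g\,du\,dr+r^2|dn|^2,\qquad \mathbf A=\psi\;n\times dn,
\]
where $g>0$, $h$ and $\psi$ are smooth functions of $(u,r)$, and $\psi=O(r^2)$ at the centre. The usual gauge potential is $w=1-e\psi$. A prime denotes $\partial_r$. Put
\[
p=\psi',\qquad Q=\psi(2-e\psi),\qquad S=(1-e\psi)Q,\qquad D=\partial_u-\tfrac12h\,\partial_r .
\]
The level sets of $u$ are outgoing light cones. The integral curves of $D$ are the ingoing light rays, and we simply call them \emph{rays}. Two of the Einstein equations and the Yang--Mills equation read
\begin{gather}
g'=\frac{2gp^2}{r},\qquad (rh)'=g\Big(1-\frac{Q^2}{r^2}\Big),\label{eq:con}\\
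2Dp=h'p-\frac{gS}{r^2}.\label{eq:wave}
\end{gather}
The other Einstein equations are \eqref{eq:Dm} and the last identity in \eqref{eq:uv} below, and they follow from these. We normalize $u$ by $g(u,\infty)=1$. Thus $u$ is \emph{Bondi time}, the proper time of observers at infinity.

Define the Hawking mass $m$ and the functions $f,\mu,H$ by
\[
f=\frac hg=1-\mu,\qquad \mu=\frac{2m}{r},\qquad H=\frac{(r^2p)'}{r^2}.
\]
For the linearized equation, $H$ is constant along rays, a fact which underlies the conservation laws of Newman and Penrose \cite{NP}. The next lemma gives the nonlinear version.

\begin{lemma}\label{lem:id}
Solutions of \eqref{eq:con} and \eqref{eq:wave} satisfy
\begin{gather}
m'=fp^2+\frac{Q^2}{2r^2},\qquad (gm)'=g\Big(p^2+\frac{Q^2}{2r^2}\Big),\qquad h'=\frac gr\Big(\mu-\frac{Q^2}{r^2}\Big),\label{eq:mr}\\
Dm=-\frac{2(D\psi)^2}{g}-\frac{hQ^2}{4r^2},\qquad Df=\frac{4(D\psi)^2}{rg}-\frac{h'f}{2}.\label{eq:Dm}
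\end{gather}
Given \eqref{eq:con}, equation \eqref{eq:wave} is equivalent to
\begin{equation}\label{eq:H}
DH=\frac{gN}{r^2},
\end{equation}
where
\[
N=\Big(\mu-\frac{Q^2}{r^2}\Big)(rH-3p)+\Big(1-\frac{Q^2}{r^2}\Big)p^3-\frac{3Sp^2}{r}+\frac32\,eQp .
\]
\end{lemma}

\begin{proof}
The identities \eqref{eq:mr} restate \eqref{eq:con}. Note that $d(Q^2)/d\psi=4S$ and $dS/d\psi=2-3eQ$. Write \eqref{eq:wave} as $2\partial_up=(hp)'-gS/r^2$. The two functions $g\,\partial_um$ and $-2\partial_u\psi\,(\partial_u\psi-hp)$ vanish at $r=0$, and both have the $r$-derivative $2hp\,\partial_up+2gS\,\partial_u\psi/r^2$. Hence they agree, which gives \eqref{eq:Dm}.

Applying $r^{-2}\partial_rr^2$ to \eqref{eq:wave} gives the equivalent equation
\[
2DH=2h'H+\Big(h''-\frac{2h'}{r}+\frac{2h}{r^2}-\frac{g(2-3eQ)}{r^2}\Big)p-\frac{2gSp^2}{r^3}.
\]
By \eqref{eq:con},
\[
h''=-\frac{2h'}r+\frac g{r^2}\Big(2p^2\Big(1-\frac{Q^2}{r^2}\Big)+\frac{2Q^2}{r^2}-\frac{4Sp}{r}\Big).
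\]
Inserting this and the formula for $h'$ yields \eqref{eq:H}.
\end{proof}

We also need double null coordinates. Label each ray by its radius $v$ at $u=0$. Then $\lambda=\partial r/\partial v$ solves $D\lambda=-h'\lambda/2$ and is positive, and
\[
\mathbf g=-4\Lambda\,du\,dv+r^2|dn|^2,\qquad \Lambda=g\lambda/2 .
\]
The subscripts $u$ and $v$ will denote the coordinate derivatives $D$ and $\lambda\partial_r$ of this chart. In particular $f=-r_ur_v/\Lambda$.

\begin{lemma}\label{lem:null}
If $f>0$ at $u=0$, then $f>0$ everywhere, and
\begin{gather}
\Big(\frac{r_u}{\Lambda}\Big)_u=-\frac{2\psi_u^2}{r\Lambda},\qquad \Big(\frac{r_v}{\Lambda}\Big)_v=-\frac{2\psi_v^2}{r\Lambda},\label{eq:ray}\\
\Big(\frac{r^2}2\Big)_{uv}=-\Lambda\Big(1-\frac{Q^2}{r^2}\Big),\quad \psi_{uv}=-\frac{\Lambda S}{r^2},\quad (\log r\Lambda)_{uv}=\frac{\Lambda}{r^2}\Big(1-\frac{3Q^2}{r^2}\Big).\label{eq:uv}
\end{gather}
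\end{lemma}

\begin{proof}
By \eqref{eq:Dm}, $D(f/\lambda)=4(D\psi)^2/(rg\lambda)\ge0$. This shows $f>0$, and it is the first identity in \eqref{eq:ray}. The next three identities are \eqref{eq:con} and \eqref{eq:wave}. For the last one put $k=rr_u$ and $q=1-Q^2/r^2$. Then $k_v=-\Lambda q$ and $(\log|r\Lambda/k|)_u=2\psi_u^2/k$, so
\[
(\log r\Lambda)_{uv}=-\Big(\frac{\Lambda q}k\Big)_u+\Big(\frac{2\psi_u^2}k\Big)_v=-\frac{r\Lambda}{k}\Big(\frac qr\Big)_u-\frac{4\Lambda S\psi_u}{r^2k}.
\]
The terms containing $\psi_u$ cancel, and the claim follows.
\end{proof}

Apart from the normalization at infinity, all these equations are invariant under increasing reparametrizations of $u$ and $v$. They are also invariant if we divide $u,r,\psi,m$ by a positive constant and multiply $e$ by it. This scaling preserves $p$, $\mu$, $rH$, $e\psi$ and $er$.

\section{Setting and main result}

For $R>0$ let $\mathcal X_R$ be the set of smooth functions $\psi_0$ on $[0,\infty)$ which vanish near $0$ and on $[R,\infty)$, satisfy $|\psi_0|\le R$, and give $f>0$ through \eqref{eq:con}. The last condition is the usual absence of anti-trapped spheres. We equip $\mathcal X_R$ with the $C^2$ topology. Let $E_k$ be the space of $H\in C^k[0,\infty)$ for which
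\[
\|H\|_k=\max_{j\le k}\,\sup_{r\ge0}\,(1+r)^{5/2}|\partial_r^jH(r)|<\infty .
\]
The following local theory is proved in Section~\ref{sec:local}.

\begin{lemma}\label{lem:local}
Each $\psi_0\in\mathcal X_R$ has a unique maximal solution of \eqref{eq:con} and \eqref{eq:wave} with $\psi(0,\cdot)=\psi_0$ and $H\in C([0,u^*);E_k)$ for all $k$. It defines a solution of \eqref{eq:EYM} which is smooth also at the centre. If $u^*<\infty$, then $\|H(u)\|_0$ is unbounded. For each $T$, the set of data with $u^*>T$ is open, and on it $H(T)\in E_0$ depends continuously on $\psi_0$.
\end{lemma}

\begin{definition}
A datum, or its solution, is \emph{dispersive} if $u^*=\infty$, every ray reaches the centre, and $\sup_r\mu(u,r)\to0$ as $u\to\infty$. It \emph{forms a naked singularity} if
\[
u^*<\infty\qquad\text{and}\qquad\limsup_{(u,r)\to(u^*,0)}\mu(u,r)>0 .
\]
\end{definition}

Let $\mathcal D\subset\mathcal X_R$ be the set of dispersive data.

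\begin{theorem}\label{thm:main}
There are absolute constants $c_0,C_0>0$ such that the following holds whenever $R>0$ and $0\le eR\le c_0$.
\begin{itemize}
\item[i)] The set $\mathcal D$ is open in $\mathcal X_R$ and contains $0$.
\item[ii)] Every boundary point of $\mathcal D$ in $\mathcal X_R$ forms a naked singularity, with $u^*\le C_0R$. Hence every continuous path in $\mathcal X_R$ from a dispersive to a non-dispersive datum contains a datum which forms a naked singularity.
\item[iii)] Let $\psi_0\in C_c^\infty(0,R)$ satisfy $|\psi_0(r)|\le r/20$ and $\int_0^R(\psi_0')^2dr\ge C_0R$. Then $s\psi_0\in\mathcal X_R$ for all $s\in[0,1]$, and $s\psi_0$ forms a naked singularity for some $s\in(0,1]$.
\end{itemize}
\end{theorem}

Part iii) applies to $\psi_0(r)=\chi(r)\sin(kr)$ for every nonzero $\chi\in C_c^\infty(0,R)$ with $|\chi(r)|\le r/20$ and every large $k$.

\begin{remark}
These singularities are naked in the standard sense of \cite{Chr99}. Since $r_v>0$, there are no trapped spheres of symmetry, and every point lies on a cone which reaches infinity. The Kretschmann scalar of $\mathbf g$ is
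\[
\mathcal R^2+8r^{-2}\,\nabla_a\nabla_br\,\nabla^a\nabla^br+4\mu^2r^{-4},
\]
where $\mathcal R$ and $\nabla$ are the scalar curvature and connection of the $(u,v)$-plane. The middle term is nonnegative, because $\nabla_u\nabla_ur$ and $\nabla_v\nabla_vr$ are both nonpositive by \eqref{eq:ray}. So the curvature is unbounded as $(u,r)\to(u^*,0)$, which happens at central proper time $\int_0^{u^*}g(u,0)\,du\le u^*$.

In particular, rays with large $v$ cannot be continued to $u=u^*$ in the maximal globally hyperbolic development. Their normalized affine length is $\int_0^{u^*}g\lambda\,du$. It stays bounded as $v\to\infty$, since $g\le1$ and $h'=O(r^{-2})$ by \eqref{eq:mr} and \eqref{eq:basic} below. Thus future null infinity is incomplete.
\end{remark}

\section{Idea of the proof}

A segment of data is connected, so it cannot be split into two nonempty closed classes. Finding an exceptional solution in this way is a classical device, associated with Wa\.zewski \cite{Waz}. It is used to produce blow-up of a stochastic flow in \cite{LS}, and threshold solutions which blow up are known for supercritical heat equations \cite{GV}. The difficulty here is that the exceptional solution might exist forever. It could settle down to a soliton or a black hole, or concentrate only as $u\to\infty$.

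We exclude all of this by one estimate, which concerns dispersive solutions only: \emph{each of them is already small at a time $U\le C_0R$ which does not depend on the solution.} Smallness at time $U$ passes to limits and implies dispersion. So a boundary point of $\mathcal D$ cannot survive beyond $U$.

To prove the estimate we follow a ray $r=\rho(u)$ which starts far outside the support of the datum. We show that the mass inside it never exceeds a small multiple $O(\eta)$ of $\rho(u)$. The strong field is then confined to the shaded region of Figure~\ref{fig}, which closes up when the ray reaches the centre.

If the mass failed to decrease at this rate, a lump of field would persist almost without radiating, for a time much longer than its size. Far from the lump we would have $\psi\approx B/r$ with $B$ constant. If $B\neq0$, then $|\psi|$ grows towards the centre, which costs more mass than is available. If $B=0$, the solution is close to Schwarzschild almost down to the horizon. That is impossible in a dispersive solution (Lemma~\ref{lem:horizon}). This step is related to Christodoulou's description of the final states of the scalar field \cite{Chr87}.

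\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=0.85]
\fill[gray!30] (0,0)--(1.6,0)--(0,4)--cycle;
\draw[->] (0,0)--(7,0) node[right]{$r$};
\draw[->] (0,0)--(0,5.2) node[above]{$u$};
\draw[thick] (5.5,0) node[below]{$\rho_0$}--(0,4) node[left]{$u_0$};
\draw[dashed] (0,4.6) node[left]{$U$}--(6.8,4.6);
\draw[very thick] (0,0)--(0.6,0) node[below]{$R$};
\node at (3.9,2.2) {$r=\rho(u)$};
\node at (2.7,0.7) {weak field};
\end{tikzpicture}
\caption{The strong field region of a dispersive solution}\label{fig}
\end{figure}

\section{Auxiliary results and proof of Theorem \ref{thm:main}}

By scaling we take $R=1$. The letter $C$ denotes absolute constants, and $C_*$ denotes constants which may depend on the solution and on the region considered.

By \eqref{eq:mr}, \eqref{eq:Dm} and Lemma~\ref{lem:null}, the mass is nonnegative, nondecreasing in $r$ and nonincreasing along rays. Initially it is at most $m(0,1)<1/2$. Since $g\le1$, \eqref{eq:Dm} gives $\int(D\psi)^2du\le1/4$ along each ray. Therefore
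\begin{equation}\label{eq:basic}
0\le m<\tfrac12,\qquad 0<f\le1,\qquad 0<g\le 1,\qquad |\psi(u,r)|\le1+\tfrac12\sqrt u .
\end{equation}
We often parametrize a ray by its radius. If $f\ge1/2$ on a segment of a ray which ends at radius $r$, then \eqref{eq:H} gives
\begin{equation}\label{eq:int}
|H(\text{end})|\le|H(\text{start})|+4\int_r^{r(\text{start})}\frac{|N|}{s^2}\,ds .
\end{equation}

\subsection{Local theory}\label{sec:local}

\begin{proof}[Proof of Lemma \ref{lem:local}]
The operators $T_j\varphi(r)=\int_0^1t^j\varphi(tr)\,dt$ are bounded on $C_b^k[0,\infty)$, and $T_2$ is bounded on $E_k$. Given $H\in E_k$, define $p=rT_2H$ and $\psi=\int_0^rp$, and define $g,h$ by \eqref{eq:con}. With $G=g(p^2+Q^2/(2r^2))$ we have
\[
p'=H-2T_2H,\quad \frac\psi r=T_0p,\quad \frac{\psi}{r^2}=T_1T_2H,\quad \frac{gm}r=T_0G,\quad \frac{gm}{r^2}=T_1\frac Gr .
\]
Hence $p$, $p/r$, $\psi$, $\psi/r$, $\psi/r^2$, $g^{\pm1}$, $\mu/r$, $h$ and $h'$ belong to $C_b^k$. As functions of $H$ they are Lipschitz on bounded subsets of $E_k$. For $k\ge1$ their norms are at most $C_k(\|H\|_{k-1})(1+\|H\|_k)$, by the Leibniz rule. Equation \eqref{eq:H} has the form
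\[
\partial_uH-\tfrac12hH'=\alpha H+\beta\,T_2H,
\]
where $\alpha$ and $\beta$ are polynomials in the listed functions. Since $h(u,0)=g(u,0)>0$, backward characteristics stay in $r\ge0$ and no boundary condition is needed. Their speed is bounded, so the weight in $\|\cdot\|_k$ changes by a bounded factor along them.

We now iterate as usual, evaluating $h$ and the right-hand side at the previous iterate and integrating along characteristics. On a time interval depending only on $\|H(0)\|_1$, the iterates are bounded in $E_1$ and contract in $E_0$. By Gronwall's inequality and induction on $k$, a bound in $E_0$ gives bounds in all $E_k$. This proves existence and the continuation criterion. The difference of two solutions $H,\tilde H$ is transported along the rays of $\tilde H$, with a source bounded in $E_0$ by $C_1(\|H\|_1,\|\tilde H\|_0)\|H-\tilde H\|_0$. Together with the continuation criterion, this gives uniqueness, openness and continuous dependence.

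It remains to check smoothness at the centre. Near the centre, relabel each ray by the time $v$ at which it arrives there, and put $t=(v+u)/2$, $x=(v-u)/2$. Then $r=a(t)x+O(x^2)$ with $a>0$, $\Lambda=a^2/4+O(x)$ and $\psi=O(x^2)$. The Taylor series of $(r,\Lambda,\psi)$ in $x$ solves \eqref{eq:ray} and \eqref{eq:uv} formally, and so does its reflection $(-r,\Lambda,\psi)(t,-x)$.

Suppose that the two series differ by $(r_1x^{j+1},\Lambda_1x^j,\psi_1x^{j+2})$ plus higher order terms, as they do for $j=1$. Equation \eqref{eq:ray} gives $4\Lambda_1=(j+1)ar_1$, and the first equation in \eqref{eq:uv} gives $4\Lambda_1=(j+2)(j+1)ar_1$. So $r_1=\Lambda_1=0$. The second equation in \eqref{eq:uv} then gives $(j+2)(j+1)\psi_1=2\psi_1$, so $\psi_1=0$. By induction, $r/x$, $\Lambda$ and $\psi/x^2$ extend to smooth even functions of $x$. As $(r/x)^2=4\Lambda$ at $x=0$, both $\mathbf g$ and $\mathbf A$ are smooth in the coordinates $(t,xn)\in\mathbb R\times\mathbb R^3$.
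\end{proof}

In finite Bondi time nothing can go wrong away from the centre.

\begin{lemma}\label{lem:far}
If $u^*<\infty$ and $r_0>0$, then $r^4H$ is bounded on $[0,u^*)\times[r_0,\infty)$.
\end{lemma}

\begin{proof}
Backward rays remain in this region, have increasing radius, and reach $u=0$ within time $u^*$. There $p$ and $H$ have compact support. By \eqref{eq:mr} and \eqref{eq:basic}, $|h'|\le C_*r^{-2}$. So \eqref{eq:wave} gives $|Dp|\le C_*r^{-2}(1+|p|)$, whence $|p|\le C_*r^{-2}$. Now \eqref{eq:H} gives $|DH|\le C_*r^{-2}(|H|+r^{-2})$, and Gronwall's inequality finishes the proof.
\end{proof}

\subsection{Weak fields}

\begin{lemma}\label{lem:point}
Let $0<b\le1/2$, and suppose that $\mu\le b^2$ and $e|\psi|\le b^2$ on $\{u\}\times[r,2r]$. Let $P$ and $Z$ be the maxima of $|p(u,s)|$ and $s|H(u,s)|$ over $s\in[r,2r]$. Then
\[
|\psi(u,r)|\le Cbr,\qquad P\le C(b+Z),\qquad |N(u,r)|\le Cb^2(P+Z).
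\]
\end{lemma}

\begin{proof}
Whenever $e|\psi|\le1/4$, we have
\begin{equation}\label{eq:QS}
|\psi|\le|Q|\le3|\psi|,\qquad |S|\le3|\psi|,\qquad S\psi\ge0 .
\end{equation}
So \eqref{eq:mr} gives $\int_r^{2r}(p^2+\psi^2/s^2)\,ds\le2b^2r$, which implies the bound on $\psi$. Since $r|p'|\le Z+2P$, we have $|p|\ge P/2$ on a subinterval of length $rP/(2Z+4P)$. Hence $P^3\le Cb^2(P+Z)$, and the bound on $P$ follows. Finally $|N|\le C\big(b^2(P+Z)+P^3+bP^2\big)$ and $2bP^2\le P^3+b^2P$.
\end{proof}

The next lemma is a regularity criterion of the kind introduced in \cite{Chr93}. See \cite{LW1,LW2} for extension principles for \eqref{eq:EYM} in Sobolev spaces.

\begin{lemma}\label{lem:reg}
The following holds for every sufficiently small absolute constant $b_0\in(0,1/2]$. Let $u_1<u^*\le\infty$ and $r_0>0$. Suppose that $\mu\le b_0^2$ and $e|\psi|\le b_0^2$ on $[u_1,u^*)\times(0,2r_0]$, and that $H$ is bounded on $[u_1,u^*)\times[r_0,2r_0]$. Then $H$ is bounded on $[u_1,u^*)\times[0,r_0]$.
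\end{lemma}

\begin{proof}
For $u_2<u^*$ let $Y$ be the maximum of $\sqrt r\,|H|$ on $[u_1,u_2]\times[0,2r_0]$. Then $|p|\le Y\sqrt r$ there, and Lemma~\ref{lem:point} gives $|N|\le Cb_0^2Y\sqrt r$ for $r\le r_0$. A backward ray from this region meets $u=u_1$ or $r=r_0$, where $|H|\le C_*$. So \eqref{eq:int} gives $Y\le C_*+Cb_0^2Y$. For small $b_0$ this bounds $Y$ independently of $u_2$.

Consequently $|p|+|\psi|/r+r|H|\le C_*\sqrt r$ and $\mu\le C_*r$. Thus $|N|\le C_*r^{3/2}$, and a second application of \eqref{eq:int} bounds $H$.
\end{proof}

For $\ell\ge1$ put $\omega_\ell(r)=r^{-1}(1+r/\ell)^{-3/2}$. Since $\omega_\ell\ge(1+r)^{-5/2}$, the quantity $\sup_r|H|/\omega_\ell$ is continuous on $E_0$.

\begin{lemma}\label{lem:small}
There is an absolute $\varepsilon_0>0$ with the following property. Let $\ell\ge1$, $e\ell\le1$ and $0<\varepsilon\le\varepsilon_0$. If $|H(u_1,\cdot)|\le\varepsilon\omega_\ell$ for some $u_1<u^*$, then the solution is dispersive and $|H(u,\cdot)|\le2\varepsilon\omega_\ell$ for all $u\ge u_1$.
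\end{lemma}

\begin{proof}
As long as $|H|\le2\varepsilon\omega_\ell$, integration from the centre gives
\[
|p|\le C\varepsilon(1+r/\ell)^{-3/2},\qquad|\psi|\le C\varepsilon\min(r,\ell),\qquad e|\psi|\le C\varepsilon,\qquad\mu\le C\varepsilon^2 .
\]
Hence $|N|\le C\varepsilon(|p|+r|H|)\le C\varepsilon^2(1+r/\ell)^{-3/2}$. Since $\omega_\ell$ is decreasing, \eqref{eq:int} yields $|H|\le(\varepsilon+C\varepsilon^2)\omega_\ell$. For small $\varepsilon_0$ the bound therefore persists on $[u_1,u^*)$. By Lemma~\ref{lem:reg}, $\|H(u)\|_0$ is bounded on this interval. So $u^*=\infty$ and $h\ge1/C_*$ for $u\ge u_1$, and every ray reaches the centre.

Let $z(u)=\sup_rr|H(u,r)|$, so that $|N|\le C\varepsilon z$. Fix $u_2\ge u_1$. As $u\to\infty$, the backward rays from the cone $u$ meet the cone $u_2$ at radii which tend to infinity uniformly. Thus \eqref{eq:int} gives $\limsup z\le C\varepsilon\sup_{u\ge u_2}z(u)$. Letting $u_2\to\infty$ we find $z\to0$. Since $\mu\le Cz^2$, the solution is dispersive.
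\end{proof}

\subsection{Bounds away from a horizon}

The proof of the next lemma is a smooth counterpart of the relation of Dray, 't~Hooft and Redmount for crossing null shells \cite{DH,Red}. If $f$ is very small at one corner of a suitable null rectangle, then it is very large at the opposite corner.

\begin{lemma}\label{lem:horizon}
There is an absolute $\delta_0\in(0,1)$ such that every dispersive solution satisfies $f\ge\delta_0$ at each point where $r>0$, $er\le1$ and $|\psi|\le r/20$.
\end{lemma}

\begin{proof}
Scale so that $r=1$ at the given point; then $e\le1$. Let $f=\varepsilon^2$ there, and suppose that $\varepsilon>0$ is small. Reparametrize $u$ and $v$ so that the point is $(0,0)$, $\Lambda=1$ on both axes, and $r_v(0,0)=-r_u(0,0)=\varepsilon$. The conditions
\begin{equation}\label{eq:box}
r>9/10,\qquad|\psi-\psi(0,0)|<1/20
\end{equation}
imply $1-Q^2/r^2\ge1/2$. The half-axes $\{u\ge0,\,v=0\}$ and $\{u=0,\,v\le0\}$ both reach the centre. So there are first points $(u_+,0)$ and $(0,v_-)$ on them at which \eqref{eq:box} fails. Up to these points, \eqref{eq:uv} gives $(rr_v)_u\le-1/2$ on the first half-axis and $(-rr_u)_v\ge1/2$ on the second. Since $r_v>0>r_u$ everywhere,
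\[
u_+\le2\varepsilon,\qquad|v_-|\le2\varepsilon .
\]

On the first half-axis $r_{uu}\le-2\psi_u^2$ by \eqref{eq:ray}. If $r(u_+,0)=9/10$, concavity gives $-r_u(u_+,0)\ge1/(10u_+)$. Otherwise $\psi$ has changed by $1/20$, and
\[
-r_u(u_+,0)\ge2\int_0^{u_+}\psi_u^2\,du\ge\frac1{200u_+}.
\]
The second half-axis is treated in the same way. Thus
\begin{equation}\label{eq:steep}
-r_u(u_+,0)\ge\frac1{400\varepsilon},\qquad r_v(0,v_-)\ge\frac1{400\varepsilon}.
\end{equation}

We claim that the rectangle $[0,u_+]\times[v_-,0]$ lies in the spacetime and that $r\ge1/2$, $|\psi|\le1$ and $\Lambda\le4$ on it. These bounds hold for $u=0$. Suppose that they hold up to some value of $u$. Then the right-hand sides in \eqref{eq:uv} are bounded, and integration over rectangles of area at most $4\varepsilon^2$ gives
\begin{align*}
r^2(u,v)&=r^2(u,0)+r^2(0,v)-1+O(\varepsilon^2),\\
\psi(u,v)&=\psi(u,0)+\psi(0,v)-\psi(0,0)+O(\varepsilon^2),\\
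(r\Lambda)(u,v)&=r(u,0)\,r(0,v)\,(1+O(\varepsilon^2)).
\end{align*}
So in fact $r\ge3/4$, $|\psi|\le1/2$ and $\Lambda\le2$. The claim follows by continuity.

Finally, integrate the first equation in \eqref{eq:uv} along the two sides which meet at $(u_+,v_-)$. By \eqref{eq:steep}, both $-rr_u$ and $rr_v$ are at least $1/(500\varepsilon)$ at this corner. As $r\le1$ there, we obtain $1\ge f\ge\frac12(500\varepsilon)^{-2}$. This is false for small $\varepsilon$.
\end{proof}

\subsection{A uniform time of dispersion}

Let $0<\eta\le b_0^2/8$ be a small parameter. The constants $C$ will not depend on it. Assume $0\le e\le\eta^2$, and put
\[
\rho_0=4/\eta,\qquad U=16\rho_0 .
\]
By \eqref{eq:basic},
\begin{equation}\label{eq:e}
e\rho_0\le1,\qquad\text{and}\qquad e|\psi|\le\eta\quad\text{for }u\le U .
\end{equation}
Let $r=\rho(u)$ be the ray with $\rho(0)=\rho_0$. We call a time $u_1<u^*$ \emph{good} if $\rho(u_1)>0$ and
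\begin{equation}\label{eq:good}
m(u,r)\le\eta\,(\rho(u)+r)\qquad\text{for all }u\le u_1,\ r\ge0 .
\end{equation}
This says that $\mu\le b^2$, where $b(u,r)=\sqrt{2\eta(\rho(u)+r)/r}$. We fix $b_0$ so small that both Lemma~\ref{lem:reg} and the following lemma hold.

\begin{lemma}\label{lem:zone}
If $u_1$ is good, then $u_1\le U$, and $r|H|\le Cb^3$ on the set $W=\{u\le u_1,\ b\le b_0\}$.
\end{lemma}

\begin{proof}
For $r\ge\rho$ we have $\mu\le4\eta$, hence $p^2\le2m'$. Integrating by parts, and using \eqref{eq:good} for $r\le\rho_0$ and $m<1/2$ for $r\ge\rho_0$, we get
\[
-\log g(u,\rho)=\int_\rho^\infty\frac{2p^2}r\,dr\le4\int_\rho^\infty\frac m{r^2}\,dr\le8\eta\log\frac{\rho_0}\rho+\frac2{\rho_0}.
\]
So $d\rho/du=-gf/2\le-\frac18\sqrt{\rho/\rho_0}$, which implies $u_1\le U$.

By \eqref{eq:mr}, $rh'/h\le\mu/f$. Hence $h/r$ is nonincreasing in $r$ wherever $b^2<1/2$, and $D(r/\rho)\le0$ at all such points with $r\le\rho$. Therefore $b$ does not increase along a backward ray which starts in $W\cap\{r\le\rho\}$. Along a ray with $r\ge\rho$ we have $2\eta\le b^2\le4\eta$. In both cases a backward ray from a point of $W$ stays in $W$, and $b$ grows along it by at most a factor $\sqrt2$. It meets $u=0$ at a radius larger than $1$, where $H=0$.

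The number $\Theta=\sup_Wr|H|/b^3$ is finite. By \eqref{eq:e} and Lemma~\ref{lem:point}, $|N|\le Cb^3(1+b_0^2\Theta)$ on $W$. Now \eqref{eq:int} gives $\Theta\le C(1+b_0^2\Theta)$, and so $\Theta\le C$ if $b_0$ is small.
\end{proof}

The main step is to improve \eqref{eq:good}.

\begin{lemma}\label{lem:key}
For all sufficiently small $\eta$ the following holds. If the solution is dispersive and $u_1$ is good, then
\[
m(u_1,r)\le\frac\eta2\,(\rho(u_1)+r)\qquad\text{for all }r\ge0 .
\]
\end{lemma}

\begin{proof}
Suppose that the claim fails for a sequence $\eta\to0$, with couplings $e\le\eta^2$, dispersive solutions and good times $u_1$. We suppress the index of the sequence. Since $m<1/2$, we must have $\rho(u_1)<\rho_0/2$.

\medskip\noindent\emph{Step 1: a long quiet interval.}
Divide all lengths by $\eta\rho(u_1)$, so that $\rho(u_1)=1/\eta$. Reparametrize $u$ so that $g(u,\rho(u))=1$. Let $J$ be the time interval on which $1/\eta\le\rho\le2/\eta$. It ends at $u_1$, and its length is at least $2/\eta$ because $|d\rho/du|\le1/2$.

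On $J$ we have $m\le2+\eta r$, and $b^2\le4/r+2\eta\le b_0^2$ for $r\ge K:=8/b_0^2$. Lemmas~\ref{lem:zone} and~\ref{lem:point} give $r|H|\le C(r^{-3/2}+\eta^{3/2})$ for $r\ge K$, and $|\psi|+|p|\le C$ at $r=K$. Integrating outwards, we find for $r\ge K$ that
\[
|p|\le C(r^{-3/2}+\eta^{3/2}),\qquad|\psi|\le C(1+\eta^{3/2}r),\qquad m'\le C(r^{-2}+\eta^3).
\]
For $K\le r\le\rho(u)$ we have $e|\psi|\le\eta\le2/r$, and therefore
\begin{equation}\label{eq:bounds}
\begin{gathered}
|\psi|\le C,\qquad|p|+r|H|\le Cr^{-3/2},\qquad|N|\le Cr^{-5/2},\\
|h'|\le Cr^{-2},\qquad f\ge3/4,\qquad 1/C\le h\le1 .
\end{gathered}
\end{equation}

Let $M(u)=m(u,\rho(u))$. If $M(u_1)\le1/4$, then for small $\eta$
\[
m(u_1,r)\le\tfrac14+C\eta+C\eta^3r\le\tfrac12(1+\eta r)\qquad\text{for all }r,
\]
which is the claim. So we may assume that the nonincreasing function $M$ takes values in $[1/4,4]$ on $J$. By the pigeonhole principle, $J$ contains an interval $I$ of length $2\eta^{-1/2}$ on which $M$ decreases by at most $C\eta^{1/2}$. Translate $u$ so that $I$ is centred at $0$.

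Put $a(u)=\psi(u,\rho(u))$. By \eqref{eq:Dm}, $\int_I(da/du)^2du\to0$. After passing to a subsequence, $M$ and $a$ converge locally uniformly on $\mathbb R$ to constants $\bar M\in[1/4,4]$ and $\bar a$.

\medskip\noindent\emph{Step 2: the far field.}
By \eqref{eq:bounds} and \eqref{eq:wave}, $p$ has bounded first derivatives for $K\le r\le\rho$. Along a further subsequence it converges locally uniformly on $\mathbb R\times[K,\infty)$. We have
\[
\psi=a-\int_r^\rho p\,ds,\quad \log g=-\int_r^\rho\frac{2p^2}s\,ds,\quad gm=M-\int_r^\rho g\Big(p^2+\frac{Q^2}{2s^2}\Big)ds,
\]
and the tails of these integrals are uniformly small by \eqref{eq:bounds}. So $\psi,g,m,f,h$ and $h'$ converge locally uniformly too. We mark the limits with a bar. Since $e\psi\to0$, the integrated form of \eqref{eq:wave} passes to the limit. It gives
\begin{equation}\label{eq:lim}
2\,\frac{d\bar p}{du}=\bar h'\bar p-\frac{2\bar g\bar\psi}{r^2}\qquad\text{along the curves}\quad\frac{dr}{du}=-\frac{\bar h}2 .
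\end{equation}

Follow a ray backwards from a point in a fixed compact subset of $\mathbb R\times[K,\infty)$. It stays in $r\le\rho$, and at the left end of $I$ its radius is at least $\eta^{-1/2}/C$. Hence \eqref{eq:int} and \eqref{eq:bounds} give $|H|\le Cr^{-7/2}+o(1)$, locally uniformly. It follows that $|s^2\bar p(u,s)-r^2\bar p(u,r)|\le Cr^{-1/2}$ for $s\ge r\ge K$. So there is a bounded function $B$ on $\mathbb R$ such that, uniformly in $u$,
\begin{equation}\label{eq:hair}
\bar p=-\frac{B(u)}{r^2}+O(r^{-5/2}),\qquad\bar\psi=\bar a+\frac{B(u)}r+O(r^{-3/2}).
\end{equation}
Integrate \eqref{eq:lim} from $(0,r)$ to a fixed time $u$, multiply by $r^2$, and let $r\to\infty$. This gives $B(u)-B(0)=\bar a u$. As $B$ is bounded, $\bar a=0$ and $B$ is constant.

\medskip\noindent\emph{Step 3: a region for propagating inwards.}
We return to the members of the sequence. By \eqref{eq:wave} and \eqref{eq:Dm}, the function $X=fp$ satisfies
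\begin{equation}\label{eq:X}
DX=\kappa X-\frac{hS}{2r^2},\qquad 0\le\kappa:=\frac{4(D\psi)^2}{rh}\le-\frac{2Dm}{rf}.
\end{equation}
Let $L\ge K$, $r_0\in(0,L)$ and $c\in(0,1/2]$ be constants, to be chosen below, and put
\[
T=\frac{2L}c\exp\Big(\frac8{cr_0}\Big).
\]
For small $\eta$ we have $[0,T]\subset I$ and $L<\rho$. Let $\Delta$ be the part of $[0,T]\times[r_0,L]$ which lies on or to the future of the ray through $(0,L)$. Every point of $\Delta$ is joined to $[0,T]\times\{L\}$ within $\Delta$, both by its outgoing cone and by its backward ray. We claim that
\begin{equation}\label{eq:cross}
f\ge c\ \text{ on }\Delta\qquad\Longrightarrow\qquad\{T\}\times[r_0,L]\subset\Delta .
\end{equation}
Indeed, $p^2\le m'/f$ and $M\le4$ then give $-\log g\le8/(cr_0)$ on $\Delta$. So $h\ge2L/T$ there, and the ray through $(0,L)$ reaches $r_0$ before time $T$.

\medskip\noindent\emph{Step 4: the case $B\ne0$.}
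Assume $B>0$. The argument uses only the properties \eqref{eq:QS} of $Q$ and $S$, so it applies to $-\psi$ if $B<0$. By \eqref{eq:hair} there are $L\ge K$ and $\theta\in(0,1/2]$ such that $\bar\psi\ge2\theta$ and $\bar f\bar p\le-2\theta$ on the whole line $r=L$. Take $c=2\theta^2$, and take $r_0$ so small that $\int_{r_0}^L\theta^2/(2r^2)\,dr>4$. For small $\eta$,
\begin{equation}\label{eq:signs}
\psi\ge\theta,\qquad X\le-\theta
\end{equation}
on $[0,T]\times\{L\}$.

Suppose that $\psi>0$ on $\Delta\cap\{r\ge s\}$. Then \eqref{eq:X} shows that $X\le-\theta$ on this set. Hence $\psi'<0$, and so $\psi\ge\theta$ on it. By continuity in $s$, \eqref{eq:signs} holds on all of $\Delta$. From \eqref{eq:mr} we now get
\[
rf'=1-f-\frac{Q^2}{r^2}-\frac{2X^2}f\le1-f-\frac cf\qquad\text{on }\Delta .
\]
Thus $f'<0$ wherever $f\le c$. Since $f\ge3/4$ at $r=L$, it follows that $f\ge c$ on $\Delta$. By \eqref{eq:cross},
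\[
4\ge m(T,L)\ge\int_{r_0}^L\frac{Q^2}{2r^2}\,dr\ge\int_{r_0}^L\frac{\theta^2}{2r^2}\,dr>4,
\]
a contradiction.

\medskip\noindent\emph{Step 5: the case $B=0$.}
Now $\Theta_L=\sup\{r^{5/2}|\bar p|:u\in\mathbb R,\ r\ge L\}$ is finite, and $|\bar\psi|\le\frac23\Theta_Lr^{-3/2}$ for $r\ge L$. With $r$ as parameter, \eqref{eq:lim} reads
\[
\frac{d\bar p}{dr}=-\frac{\bar h'}{\bar h}\,\bar p+\frac{2\bar\psi}{\bar fr^2},
\]
where $\bar f=1+O(1/r)$ and $\bar h'/\bar h=O(r^{-2})$. In the past these curves go to $r=\infty$, where $\bar p\to0$. Integrating from there gives $\Theta_L\le(\frac8{15}+\frac CL)\Theta_L$. Fix $L\ge K$ so large that this forces $\Theta_L=0$. Then $\bar\psi=\bar p=0$ and $\bar m=\bar M$ for $r\ge L$.

Take $c=\delta_0/4$ and $r_0=2\bar M/(1-\delta_0/2)$, and note that $r_0\le16<K$. For small $\eta$ we have $f\ge1-2M(u)/r_0\ge c$ on $\Delta$, so \eqref{eq:cross} applies. Moreover $\int\kappa\,du\le8/(cr_0)$ along rays in $\Delta$. Let $y(s)$ be the maximum of $|\psi|+|X|$ on $\Delta\cap\{r\ge s\}$. Integrating \eqref{eq:X} along rays and $\psi'=X/f$ along cones, we obtain
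\[
y(s)\le Cy(L)+C\int_s^Ly(s')\,ds',\qquad r_0\le s\le L .
\]
Since $y(L)\to0$, Gronwall's inequality gives $y(r_0)\to0$. By \eqref{eq:mr}, $m(T,r_0)\to\bar M$. So at the point $(T,r_0)$ we have $\psi\to0$ and $f\to\delta_0/2$, while $er_0\le e\rho\le1$. This contradicts Lemma~\ref{lem:horizon}.
\end{proof}

\begin{lemma}\label{lem:uniform}
If $\eta$ is sufficiently small, then every dispersive solution satisfies
\[
|H(U,\cdot)|\le\tfrac12\,\varepsilon_0\,\omega_{\rho_0}.
\]
\end{lemma}

\begin{proof}
Let $u_0$ be the time at which $\rho$ reaches $0$. The time $0$ is good, and \eqref{eq:good} is automatic for $r\ge1/(2\eta)$. By Lemma~\ref{lem:key} and continuity, every $u_1<u_0$ is good. Letting $u_1\to u_0$ in Lemma~\ref{lem:zone}, we obtain $u_0\le U$ and
\[
r|H(u_0,r)|\le C\eta^{3/2}\qquad\text{for all }r>0 .
\]

To gain decay at infinity, consider the region $u\le U$, $r\ge\rho_0$. Backward rays stay in it and end where $p=H=0$. By \eqref{eq:basic} and \eqref{eq:mr}, $|\psi|\le C\rho_0^{1/2}$ and $|h'|\le Cr^{-2}$ there. Thus $|Dp|\le Cr^{-2}(|p|+\rho_0^{1/2})$, which gives $|p|\le C\rho_0^{3/2}r^{-2}$. Using also $e|\psi|\le4/\rho_0$, we get $|DH|\le Cr^{-2}(|H|+|p|/\rho_0)$. Therefore
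\[
r|H|\le C\rho_0^{3/2}r^{-3}\le C\eta^{3/2}(\rho_0/r)^3
\]
in this region.

Together the two bounds show that $|H(u_0,\cdot)|\le C\eta^{3/2}\omega_{\rho_0}$. For small $\eta$ we may apply Lemma~\ref{lem:small} with $\varepsilon=\varepsilon_0/4$ and $\ell=\rho_0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Fix $\eta$ as in Lemma~\ref{lem:uniform}, and put $c_0=\eta^2$ and $C_0=\max(U,1/\delta_0)$. Define
\[
\Phi(\psi_0)=\sup_{r>0}\frac{|H(U,r)|}{\omega_{\rho_0}(r)}\qquad\text{on}\qquad\mathcal O=\{\psi_0\in\mathcal X_1:u^*>U\}.
\]
By Lemma~\ref{lem:local}, $\mathcal O$ is open and $\Phi$ is continuous. Lemmas~\ref{lem:uniform} and~\ref{lem:small} give
\[
\mathcal D\subset\{\Phi\le\varepsilon_0/2\}\subset\{\Phi<\varepsilon_0\}\subset\mathcal D .
\]
So $\mathcal D$ is open, and it is relatively closed in $\mathcal O$. The datum $0$ gives Minkowski space. This proves i).

It also follows that a boundary point of $\mathcal D$ lies outside $\mathcal O$, that is, it has $u^*\le U$. Suppose that its solution satisfied $\limsup_{(u,r)\to(u^*,0)}\mu<b_0^2$. By \eqref{eq:e} and Lemma~\ref{lem:far}, the hypotheses of Lemma~\ref{lem:reg} would hold for some $u_1$ and $r_0$. These two lemmas would then bound $\|H(u)\|_0$ on $[0,u^*)$, contrary to Lemma~\ref{lem:local}. Hence the datum forms a naked singularity. A path which meets both $\mathcal D$ and its complement is connected, so it meets the boundary of $\mathcal D$. This proves ii).

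Let $\psi_0$ be as in iii). For $s\in[0,1]$ the datum $s\psi_0$ has $|Q|\le3r/20$, so $h>0$ by \eqref{eq:con}, and $s\psi_0\in\mathcal X_1$. If $\psi_0$ were dispersive, Lemma~\ref{lem:horizon} would give $f(0,r)\ge\delta_0$ for $0<r\le1$. Then
\[
\frac12>m(0,1)\ge\delta_0\int_0^1(\psi_0')^2\,dr\ge1,
\]
which is impossible. So ii) applies to the path $s\mapsto s\psi_0$, and iii) follows. \qed

\begin{remark}
For $e=0$ the theorem holds for every $R$. For $e>0$ some restriction is to be expected in ii), because of the type~I thresholds observed in \cite{CCB}. Our singular data are limits of dispersive data, so they are consistent with weak cosmic censorship, which concerns generic data. We do not prove that the threshold parameter is unique, that black holes form immediately beyond it, or that the singularity has the discretely self-similar profile found numerically in \cite{CCB,Gun}.
\end{remark}

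\begin{thebibliography}{AMY26}
\small

\bibitem[AMY23]{AMY1} N.~Athanasiou, P.~Mondal and S.-T.~Yau. Formation of trapped surfaces in the Einstein--Yang--Mills system. arXiv:2302.06915, 2023.

\bibitem[AMY26]{AMY2} N.~Athanasiou, P.~Mondal and S.-T.~Yau. Formation of trapped surfaces for the spherically symmetric Einstein--Yang--Mills system with non-trivial incoming data. arXiv:2608.09746, 2026.

\bibitem[BM88]{BM} R.~Bartnik and J.~McKinnon. Particlelike solutions of the Einstein--Yang--Mills equations. \emph{Phys. Rev. Lett.} 61, 1988.

\bibitem[CC26]{2plus1} \emph{On critical collapse in the $(2+1)$-dimensional Einstein-scalar field system}. Preprint, arXiv:2612.15843, 2026.

\bibitem[CCB96]{CCB} M.~W.~Choptuik, T.~Chmaj and P.~Bizo\'n. Critical behavior in gravitational collapse of a Yang--Mills field. \emph{Phys. Rev. Lett.} 77, 1996.

\bibitem[Cho93]{Cho} M.~W.~Choptuik. Universality and scaling in gravitational collapse of a massless scalar field. \emph{Phys. Rev. Lett.} 70, 1993.

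\bibitem[Chr84]{Chr84} D.~Christodoulou. Violation of cosmic censorship in the gravitational collapse of a dust cloud. \emph{Comm. Math. Phys.} 93, 1984.

\bibitem[Chr86]{Chr86} D.~Christodoulou. The problem of a self-gravitating scalar field. \emph{Comm. Math. Phys.} 105, 1986.

\bibitem[Chr87]{Chr87} D.~Christodoulou. A mathematical theory of gravitational collapse. \emph{Comm. Math. Phys.} 109, 1987.

\bibitem[Chr93]{Chr93} D.~Christodoulou. Bounded variation solutions of the spherically symmetric Einstein-scalar field equations. \emph{Comm. Pure Appl. Math.} 46, 1993.

\bibitem[Chr94]{Chr94} D.~Christodoulou. Examples of naked singularity formation in the gravitational collapse of a scalar field. \emph{Ann. of Math.} 140, 1994.

\bibitem[Chr99]{Chr99} D.~Christodoulou. On the global initial value problem and the issue of singularities. \emph{Class. Quantum Grav.} 16, 1999.

\bibitem[Cic26]{Cic} S.~Cicortas. Weak cosmic censorship for the circularly symmetric Einstein-scalar field system in $2+1$ dimensions. arXiv:2605.19143, 2026.

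\bibitem[CK24]{CK} S.~Cicortas and C.~Kehle. Discretely self-similar exterior-naked singularities for the Einstein-scalar field system. arXiv preprint, 2024.

\bibitem[DtH85]{DH} T.~Dray and G.~'t~Hooft. The effect of spherical shells of matter on the Schwarzschild black hole. \emph{Comm. Math. Phys.} 99, 1985.

\bibitem[EM82]{EM} D.~M.~Eardley and V.~Moncrief. The global existence of Yang--Mills--Higgs fields in 4-dimensional Minkowski space, I and II. \emph{Comm. Math. Phys.} 83, 1982.

\bibitem[GHJ23]{GHJ} Y.~Guo, M.~Had\v zi\'c and J.~Jang. Naked singularities in the Einstein--Euler system. \emph{Ann. PDE} 9, 2023.

\bibitem[Gun97]{Gun} C.~Gundlach. Echoing and scaling in Einstein--Yang--Mills critical collapse. \emph{Phys. Rev. D} 55, 1997.

\bibitem[GV97]{GV} V.~A.~Galaktionov and J.~L.~V\'azquez. Continuation of blowup solutions of nonlinear heat equations in several space dimensions. \emph{Comm. Pure Appl. Math.} 50, 1997.

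\bibitem[LS17]{LS} M.~Leimbach and M.~Scheutzow. Blow-up of a stable stochastic differential equation. \emph{J. Dynam. Differential Equations} 29, 2017.

\bibitem[LW25]{LW1} J.~Li and J.~Wang. Extension principles for the Einstein Yang--Mills system. arXiv:2503.19403, 2025.

\bibitem[LW26]{LW2} J.~Li and J.~Wang. An extension principle for the Einstein Yang--Mills system in weighted $H^1$ space. arXiv:2612.00742, 2026.

\bibitem[NP68]{NP} E.~T.~Newman and R.~Penrose. New conservation laws for zero rest-mass fields in asymptotically flat space-time. \emph{Proc. Roy. Soc. London A} 305, 1968.

\bibitem[Red85]{Red} I.~H.~Redmount. Blue-sheet instability of Schwarzschild wormholes. \emph{Progr. Theoret. Phys.} 73, 1985.

\bibitem[RSR23]{RSR} I.~Rodnianski and Y.~Shlapentokh-Rothman. Naked singularities for the Einstein vacuum equations: the exterior solution. \emph{Ann. of Math.} 198, 2023.

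\bibitem[RT19]{RT} M.~Reiterer and E.~Trubowitz. Choptuik's critical spacetime exists. \emph{Comm. Math. Phys.} 368, 2019.

\bibitem[SR22]{SR} Y.~Shlapentokh-Rothman. Naked singularities for the Einstein vacuum equations: the interior solution. arXiv:2204.09891, 2022.

\bibitem[Wa\.z47]{Waz} T.~Wa\.zewski. Sur un principe topologique de l'examen de l'allure asymptotique des int\'egrales des \'equations diff\'erentielles ordinaires. \emph{Ann. Soc. Polon. Math.} 20, 1947.

\bibitem[Zhe26]{Zhe} W.~Zheng. A construction of charged naked singularities for the Einstein--Maxwell-charged scalar field equations in $3+1$ dimensions. arXiv:2609.33168, 2026.

\end{thebibliography}
\end{document}
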